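# Shortest paths in planar and minor-free digraphs in polynomial time and $n^{\varepsilon}$ space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$, we solve reachability and shortest paths in planar digraphs deterministically in polynomial time and $O(n^\varepsilon)$ space. The best previous space bound was $\tilde O(\sqrt n)$, even for reachability. The result extends to every class excluding a fixed minor, allows negative weights, and needs no embedding or decomposition. Consequently, exact edit distance and longest common subsequence are computable in polynomial time and $O(n^\varepsilon)$ space. For these two problems it was open whether $O(n^{1-\delta})$ space suffices for any $\delta>0$.

## 1. Introduction

The input is read-only, the output is write-only, and space means bits of working memory. Directed reachability can be solved in polynomial time and near-linear space, or in $O(\log^2 n)$ space and $n^{O(\log n)}$ time [Sav]. In polynomial time, the best known space bound is $n/2^{\Theta(\sqrt{\log n})}$ [BBRS]. Much work has therefore gone into planar graphs and related problems.

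### Previous results

To our knowledge, the best space bounds for polynomial-time algorithms are as follows. Here $n$ is the number of vertices or the sequence length.

| Problem | Space | Source |
|---|---|---|
| Planar reachability | $\tilde O(n^{1/2})$ | [AKNW], after [INPVW] |
| Grid reachability | $O(n^{1/4+\varepsilon})$ | [JT] |
| Planar shortest paths and negative cycles, polynomially bounded weights | $O(n^{1/2+\varepsilon})$ | [CT1] |
| Constant-genus reachability | $\tilde O(n^{1/2})$ | [GJT] |
| Minor-free reachability, given a decomposition | $\tilde O(n^{2/3})$ | [CPTVY] |
| Edit distance, longest common subsequence (LCS) | $n/2^{\Theta(\sqrt{\log n})}$ | [KHO] |
| Longest increasing subsequence (LIS) | $\sqrt n/2^{\Theta(\sqrt{\log n})}$ | [LIS] |

Space $O(n^\varepsilon)$ was known for reachability in special classes, notably layered planar digraphs [CT2] and unique-path digraphs [KKR].

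The algorithm of Kiyomi, Horiyama and Otachi [KHO] takes $O(n^3)$ time. They leave polynomial time with $O(n^{1-\delta})$ space open, crediting the question to Cheng et al. In 2026, Chmel et al. [CDKMR] still identify this space bound as the frontier, and match it with catalytic memory.

### New results

A digraph is *$K_h$-minor-free* if its underlying undirected graph is. Let $N\ge n$ be the input length. Constants hidden in $O(\cdot)$ may depend on $h$.

**Theorem 1.** Fix $h$. There is a deterministic algorithm that takes a $K_h$-minor-free digraph with integer arc weights in binary, vertices $s,t$, and an integer $2\le k\le n$. It decides whether there is a negative cycle. If there is none, it outputs a shortest $s$–$t$ path and its weight, or reports that $t$ is unreachable. With $\lambda=\lceil\log_k n\rceil$, it uses
$$N^{O(\lambda^2)}\text{ time}\qquad\text{and}\qquad O(\lambda^2k^2\log N)\text{ space}.$$

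Fix $0<\varepsilon\le1$ and take $k=\lceil n^{\varepsilon/3}\rceil$. For weights of polynomial bit length, this gives **time $n^{O(1/\varepsilon^2)}$ and space $O(n^\varepsilon)$**.

**Corollary 2.** For every $\varepsilon>0$, edit distance, LCS, LIS and dynamic time warping can be computed exactly, with an optimal alignment or subsequence, in polynomial time and $O(n^\varepsilon)$ space. Alignment costs may be any logspace-computable integers.

These results improve every space bound in the table. For strings we also improve the time and space of [KHO] simultaneously.

**Theorem 3.** For $2\le k\le n^{1/4}$, edit distance and LCS, with an optimal alignment, can be computed on a word RAM in $O(n^2k^2)$ time and $O((n/k)\log n)$ bits. In particular, $O(n^{5/2})$ time and $O(n^{3/4}\log n)$ bits suffice.

We do not obtain polylogarithmic space in polynomial time, and we do not improve the bound for general digraphs.

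### The idea

Allauzen and Mohri [AM] align a string with an automaton by computing shortest distances in a graph that is never stored. They work level by level and keep only two levels. They recover the path by recomputing it between intermediate vertices, following Hirschberg [Hir].

We use the second device to compress the levels of the first. Suppose shortest paths with at most $L$ arcs can already be recomputed. Then a shortest path with at most $kL$ arcs can be stored as $k+1$ waypoints. We sweep through $k$ levels, where level $i$ consists of the shortest paths from $s$ with at most $iL$ arcs.

A level is too large to store. Instead we extend it to a spanning tree and keep only $O(k)$ root paths, chosen to cut the graph into pieces that are $k$ times smaller. This separator may contain very many vertices, but its description, which also determines the relevant distances on it, takes only $O(k^2)$ words. The rest of the level is recomputed by recursion on the pieces, without reference to earlier levels.

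Recursion on path length goes back to [Sav, BBRS], and landmarks on paths are used in [KKR]. Root-path separators are due to Lipton and Tarjan [LT], and were developed in [Tho, AG]. Section 3 adapts standard decomposition arguments [Epp, DMW] to arbitrary spanning trees. The main new step is Lemma 8.

## 2. Preliminaries

We assume that the input digraph $G$ has no loops or parallel arcs, as these are handled trivially. Paths are simple. Connectivity, components and spanning trees refer to the underlying undirected graph. We identify a vertex set with the subgraph it induces. A *root path* of a rooted forest is the path from a vertex to its root.

**Small-space computation.** Long intermediate objects, such as paths and trees, are never stored. Each entry is recomputed when it is needed. When subroutines are composed in this way, their space bounds add and their time bounds multiply. All searches run in lexicographic order.

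Sums of lists of binary integers can be computed and compared in logspace. Undirected connectivity is in logspace [Rei]. Hence so is the parent function of a canonical spanning tree with a given root [NT]. Keep an edge if its ends are not connected by earlier edges. The parent of a non-root vertex $v$ is then the tree neighbour that remains connected to the root in the tree when $v$ is deleted.

**Tree decompositions.** An *adhesion set* is the intersection of two adjacent bags. The *torso* of a bag is the graph it induces, with each of its adhesion sets made into a clique. We use three standard facts about a tree decomposition of a graph $\Gamma$ [Die, Ch. 12].

- Every clique lies in a bag.
- For a bag $W$ and a component $J$ of $\Gamma-W$, the neighbourhood $\partial J$ lies in one adhesion set of $W$.
- For every vertex set $K$ there is a *central bag* $W$, meaning that each component of $\Gamma-W$ contains at most $|K|/2$ vertices of $K$.

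A graph is *$a$-nearly embedded* if it equals $\Gamma_0\cup\Gamma_1\cup\dots\cup\Gamma_p$ with $p\le a$, where:

- $\Gamma_0$ is embedded in a surface of Euler genus at most $a$, avoiding the interiors of $p$ disjoint closed discs.
- The *vortices* $\Gamma_1,\dots,\Gamma_p$ are pairwise disjoint. The boundary of disc $i$ meets $\Gamma_0$ exactly in $\Omega_i=V(\Gamma_0)\cap V(\Gamma_i)$.
- Each vortex $\Gamma_i$ has a path decomposition $(V_x)_{x\in\Omega_i}$, in boundary order, with $x\in V_x$ and $|V_x|\le a$.

**Structure theorem** (Robertson and Seymour [RS]; see [Die, Ch. 12]). For each $h$ there is an $a\ge1$ such that every $K_h$-minor-free graph has a tree decomposition with two properties. Each torso is $a$-nearly embedded after deleting at most $a$ *apex* vertices, and each adhesion set has size at most $a$.

The adhesion bound follows from the first property by enlarging $a$, since cliques in such torsos have bounded size [DMW]. We use only the existence of the decomposition. Fix $a$ and put
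$$c=(10a+3)(a+1).$$

## 3. Separators made of root paths

Call a connected graph $D$ **$m$-splittable** if the following holds for every rooted spanning tree $T$ and every $K\subseteq D$ with $|K|>m$. There are at most $c$ root paths of $T$ whose deletion leaves at most $|K|/2$ vertices of $K$ in each component. Every connected graph with at most $m$ vertices is $m$-splittable.

**Lemma 4** (see [Epp, DMW]). Let $T$ be a rooted spanning tree of a connected graph of Euler genus $g$. The graph has a tree decomposition in which each bag is the union of at most $2g+3$ root paths.

*Proof.* The one-vertex case is trivial. Otherwise take a cellular embedding of Euler genus $g$. Add edges, allowing loops and parallel edges, until each face has at most three corners. The duals of the edges outside $T$ form a connected spanning subgraph of the dual. Let $T^*$ be a spanning tree of it. By Euler's formula, the set $Y$ of edges neither in $T$ nor dual to an edge of $T^*$ has size $g$.

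Use $T^*$ as the decomposition tree. The bag of a face consists of the root paths of its corners and of the ends of all edges in $Y$. Every edge lies in a bag.

It remains to show that the bags containing a vertex $v$ are connected in $T^*$. Let $T_v$ be the subtree rooted at $v$. If $v$ is the root, or $T_v$ contains an end of an edge in $Y$, then $v$ is in every bag. Otherwise, $v$ is in the bags of exactly those faces with a corner in $T_v$. The boundary of a thin neighbourhood of $T_v$ visits exactly these faces. It crosses the parent edge of $v$ once, and otherwise crosses only edges dual to $T^*$. Omitting that one crossing gives a walk in $T^*$ through exactly these faces. ∎

Taking a central bag shows that every connected planar graph is $m$-splittable for all $m$. A reader interested only in planar graphs may skip to Section 4 and take $Z=A=\emptyset$ in Section 4.4.

**Lemma 5.** Let $\Gamma$ be $a$-nearly embedded, and let $F\subseteq\Gamma$ be a nonempty rooted forest with at most $a$ roots. Then $\Gamma[V(F)]$ has a tree decomposition in which each bag is covered by at most $c$ root paths of $F$.

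*Proof.* Let $\Omega=\bigcup_i\Omega_i$. Start with the subgraph of $\Gamma_0$ induced by $\Omega\cup(V(F)\cap V(\Gamma_0))$. Join consecutive vertices of each $\Omega_i$. Add a vertex $z$ adjacent to all of $\Omega$ and to the roots of $F$ in $\Gamma_0$. Call the result $\Gamma'$.

The Euler genus of $\Gamma'$ is at most $5a$. To see this, draw inside disc $i$ the new edges on $\Omega_i$ and a vertex $z_i$ adjacent to all of $\Omega_i$. Join $z$ to the $z_i$ and to the roots using at most $2a$ handles. Then contract the edges $zz_i$.

Define a spanning tree $T'$ of $\Gamma'$ rooted at $z$. Every neighbour of $z$ has parent $z$. Every other vertex except $z$ keeps its parent in $F$. Such a vertex is in no vortex, so its parent edge belongs to $\Gamma_0$, and hence to $\Gamma'$. Each root path of $T'$ contains at most one vertex of $\Omega$, and its vertices in $V(F)$ lie on one root path of $F$.

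Apply Lemma 4 to $T'$. To each bag add $V_x$ for every $x\in\Omega$ originally in that bag. This covers all vortex edges. A vertex $y$ of a vortex $\Gamma_i$ now occurs in exactly the bags that originally met $\{x\in\Omega_i:y\in V_x\}$. This set is connected in $\Gamma'$, so those bags form a subtree.

Restricting the bags to $V(F)$ gives a tree decomposition of $\Gamma[V(F)]$. Each bag is covered by $10a+3$ root paths of $F$ and at most $a(10a+3)$ further vertices. Cover each further vertex by its own root path. ∎

For an integer $q\ge1$, call a connected graph $B$ **$q$-solid** if, for every $S\subseteq B$ with $|S|\le c$, the graph $B-S$ has a component with more than $|B|-q$ vertices.

**Lemma 6.** Let $B$ be $K_h$-minor-free and $q$-solid, with $|B|>4q$. There is a set $A$ of at most $c$ vertices such that every component of $B-A$ is $4q$-splittable.

*Proof.* In the decomposition of $B$ given by the structure theorem, let $W$ be a central bag for the set of all vertices. Let $A$ be the apex set of its torso, and let $\Gamma$ be the torso minus $A$.

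Call the components of $B-W$ *lobes*. For a lobe $J$, the set $\partial J$ is a clique of the torso of size at most $a$. The lobe is a component of $B-\partial J$, and $|J|\le|B|/2<|B|-q$. By solidity, another component has more than $|B|-q$ vertices. Hence $|J|<q$.

Let $D$ be a component of $B-A$, let $T$ be a rooted spanning tree of $D$, and let $K\subseteq D$ with $|K|>4q$. Each lobe is contained in $D$ or disjoint from it. The set $W'=W\cap D$ is nonempty because $|D|>q$.

Define a forest $F$ on $W'$: the parent of $v$ is its nearest proper $T$-ancestor in $W'$, if there is one. The $T$-path from $v$ to this parent is an edge or has its interior in one lobe. Therefore $F\subseteq\Gamma$. If the root of $T$ is in $W'$, then $F$ has one root. Otherwise the root of $T$ is in a lobe $J$, and all roots of $F$ lie in $\partial J$. Every root path of $F$ has its vertices on a root path of $T$. By Lemma 5, $\Gamma[W']$ has a tree decomposition whose bags are each covered by $c$ root paths of $T$.

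For each lobe $J\subseteq D$, the clique $\partial J\setminus A$ lies in one of these bags. Attach to that bag a new leaf bag $J\cup(\partial J\setminus A)$. The result is a tree decomposition of $D$. Take a central bag for $K$.

If it is an old bag, delete the $c$ root paths covering it. If it is the leaf bag of $J$, delete the root paths of the at most $a$ vertices in $\partial J\setminus A$. Each remaining component then either avoids the central bag or lies inside $J$, and $|J|<|K|/2$. ∎

## 4. The algorithm

Until Section 4.5, correctness statements assume that $G$ has no negative cycle. The resource bounds do not use this assumption.

### 4.1 Coded paths

Number the arcs $e_1,\dots,e_\mu$ and replace the weights $w$ by
$$w'(e_j)=2^{\mu+1}w(e_j)+2^j.$$
Every cycle now has positive weight, and distinct paths with the same ends have distinct weights. So if $v$ is reachable from $u$, there is a unique lightest $u$–$v$ walk $\pi(u,v)$. It is a path and is shortest for $w$. Its subpath from $x$ to $y$ is $\pi(x,y)$. We never store weights. Walks are compared in logspace when needed.

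An **$L$-router** is a function $R$ that assigns to each pair $(u,v)$ a directed $u$–$v$ path or $\bot$, such that $R(u,v)=\pi(u,v)$ whenever $\pi(u,v)$ exists and has at most $L$ arcs. Fix an $L$-router $R$ with $L\le n$. We will construct a $kL$-router.

Cut a directed path after arcs $L,2L,\dots$ into blocks of at most $L$ arcs. The path is **coded** if it has at most $kL$ arcs and each block equals $R(x,y)$, where $x,y$ are the ends of the block. A one-vertex path is coded. We note three properties.

- A coded path can be stored as at most $k+1$ vertices, and recovered using $R$.
- Whether a walk is a coded path can be tested in logspace using $R$.
- Every $\pi(u,v)$ with at most $kL$ arcs is coded.

For a family of walks with common ends, **best** denotes the lightest member that is a coded path, or $\bot$ if there is none. Concatenations involving $\bot$ are discarded. If the family contains $\pi(u,v)$, and this path has at most $kL$ arcs, then best returns it.

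Call $\pi(s,t)$ **$U$-short** if it exists, lies in $U$, and has at most $kL$ arcs. Here $\pi$ always refers to the whole graph $G$. A **candidate function** on $U$ assigns to each $(s,t)\in U^2$ a coded $s$–$t$ path of $G$ or $\bot$. It is a **solver** for $U$ if it returns $\pi(s,t)$ whenever that path is $U$-short. A solver for $V(G)$ is a $kL$-router.

Large vertex sets are given by membership tests. In Lemmas 7 and 8, a call to $R$, to the given membership test, or to a given candidate function counts as one step, and its internal space is not counted. Section 4.5 accounts for these calls.

### 4.2 Deleting a few vertices

The first tool is Bellman–Ford on a stored vertex set, as in [CT1].

**Lemma 7.** Given a list $Z\subseteq U$ and a candidate function $Q$ on $U\setminus Z$, one can evaluate a candidate function $\mathrm{Hub}(U,Z,Q)$ on $U$ in polynomial time and $O((|Z|+1)k\log N)$ space. If $Q$ is a solver, so is $\mathrm{Hub}(U,Z,Q)$.

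*Proof.* On input $(s,t)$, let $Z'=Z\cup\{s,t\}$. For each $z\in Z'$ store $P_z$, which is a coded $s$–$z$ path or $\bot$. Initially $P_s$ is the one-vertex path and all other entries are $\bot$.

Perform $|Z'|$ rounds. In each round, for all $y,z\in Z'$, replace $P_z$ by the best of
$$P_z,\qquad P_y\cdot(y,z),\qquad P_y\cdot(y,u)\cdot Q(u,v)\cdot(v,z)\quad(u,v\in U\setminus Z),$$
using only arcs that exist. Return $P_t$.

Suppose $Q$ is a solver and $\pi(s,t)$ is $U$-short. Let $s=z_0,z_1,\dots$ be its vertices in $Z'$, in order. The part strictly between $z_{j-1}$ and $z_j$ is empty or $(U\setminus Z)$-short. By induction, $P_{z_j}=\pi(s,z_j)$ from the end of round $j$ onward. ∎

### 4.3 The compressed sweep

**Lemma 8.** Let $D$ be connected with $|D|\le km$. Suppose a candidate function $Q_C$ is given for each $C\subseteq D$ with $|C|\le m$. One can evaluate a candidate function $\mathrm{Sweep}(D)$ on $D$ in polynomial time and $O(k^2\log N)$ space. It is a solver if $D$ is $m$-splittable and every $Q_C$ is a solver.

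Moreover, whenever $Q_C$ is called, membership in $C$ can be decided in logspace from the stored data, using only $R$ and membership in $D$.

*Proof.* Let the input be $(s,t)$. Let $T^{\rm aux}$ be the canonical spanning tree of $D$ rooted at $s$.

We define functions $f_0,\dots,f_k$ on $D$. Each $f_i(v)$ is a coded $s$–$v$ path or $\bot$, and $f_i(s)$ is always the one-vertex path. Put $f_0(v)=\bot$ for $v\ne s$. For $i=0,\dots,k-1$, Steps 1–3 below use $f_i$ to build a stored list $\mathcal L_i$, which defines $f_{i+1}$. The output is $f_k(t)$.

**Step 1: an implicit spanning tree.** Call $v$ *consistent* if $f_i(v)$ is a path inside $D$ and, for every vertex $x$ on it, $f_i(x)$ is its prefix ending at $x$. The vertex $s$ is consistent. If $v$ is consistent, so is every vertex of $f_i(v)$.

Assign parents as follows.

- The parent of a consistent vertex $v\ne s$ is its predecessor on $f_i(v)$.
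- The parent of an inconsistent vertex is its parent in $T^{\rm aux}$.

From any vertex $v$, the parent pointers follow $T^{\rm aux}$ to the first consistent vertex $b(v)$, possibly $v$ itself. They then follow $f_i(b(v))$ backward to $s$. So they define a spanning tree $T_i$ of $D$, computable in logspace given $f_i$.

The *record* of $v$ is the pair $(P,v)$, where $P=f_i(b(v))$ is stored as a coded path. It takes $O(k\log N)$ bits. The root path of $v$ consists of $P$ and the $T^{\rm aux}$-path from $v$ to the last vertex of $P$. Thus **the root path can be recovered from the record without using $f_i$**. Its vertices outside $P$ are all inconsistent.

**Step 2: a stored separator.** Start $\mathcal L_i$ with the record of $s$. Let $X_i$ denote the union of the root paths recorded in $\mathcal L_i$.

While $D-X_i$ has a component $K$ with $|K|>m$, search all choices of at most $c$ root paths of $T_i$. Look for a choice whose deletion from $D$ leaves at most $|K|/2$ vertices of $K$ in each component, and add its records to $\mathcal L_i$. If there is no such choice, stop and return $\bot$. This cannot happen when $D$ is $m$-splittable.

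Of any two sets $K$ processed by this loop, the later is either disjoint from the earlier or contained in it with at most half its size. Hence those with size in $(2^jm,2^{j+1}m]$ are pairwise disjoint, and there are at most $k/2^j$ of them. Summing over $j\ge0$, the loop runs at most $2k$ times. So $\mathcal L_i$ has at most $2ck+1$ records.

**Step 3: the next level.** For $v\ne s$, let $f_{i+1}(v)$ be the best of all walks of the forms
$$P[s,x]\cdot R(x,v),\tag{1}$$
$$P[s,x]\cdot(x,u)\cdot Q_C(u,y)\cdot R(y,v).\tag{2}$$
Here $P$ is the coded path of a record in $\mathcal L_i$, and $P[s,x]$ is its prefix ending at a vertex $x$. In (2), $C$ is a component of $D-X_i$, the vertices $u,y$ lie in $C$, and $(x,u)$ is an arc.

**Resources.** Evaluating $f_{i+1}$ means enumerating polynomially many walks. It uses $\mathcal L_i$, but no earlier list and no earlier function $f_j$. We may therefore erase $\mathcal L_{i-1}$ once $\mathcal L_i$ is complete. At most two lists are stored at a time, which takes $O(k^2\log N)$ bits.

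Steps 1–3 involve a constant number of nested polynomial-time routines, independently of $i$. Apart from the lists, each needs $O(k\log N)$ bits. A component $C$ is specified by $s$, $\mathcal L_i$ and one of its vertices. Membership in $C$ is tested by decoding the records and testing undirected connectivity.

**Correctness.** Assume that $D$ is $m$-splittable and that all $Q_C$ are solvers. Let $D_i$ be the set of $v$ for which $\pi(s,v)$ exists, lies in $D$, and has at most $iL$ arcs. We prove by induction that
$$f_i(v)=\pi(s,v)\quad\text{for all }v\in D_i.\tag{3}$$
This holds for $i=0$. Suppose it holds for some $i<k$. If $v\in D_i$, all vertices of $\pi(s,v)$ belong to $D_i$. So (3) implies that every vertex of $D_i$ is consistent.

Let $v\in D_{i+1}\setminus\{s\}$. Choose $y\in D_i$ on $\pi(s,v)$ with at most $L$ arcs after it. Then $R(y,v)=\pi(y,v)$. Let $x$ be the last vertex of $\pi(s,y)$ in $X_i$, which exists because $s\in X_i$.

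Since $x\in D_i$, it is consistent. It therefore lies on the coded path $P$ of some record. The last vertex of $P$ is consistent, so
$$P[s,x]=f_i(x)=\pi(s,x).$$

If $x=y$, then $\pi(s,v)$ has form (1). Otherwise let $u$ be the successor of $x$ on $\pi(s,y)$. The path $\pi(u,y)$ lies in $D$ and avoids $X_i$, so it lies in one component $C$ of $D-X_i$. It is $C$-short, so $Q_C(u,y)=\pi(u,y)$. Thus $\pi(s,v)$ has form (2).

In both cases $f_{i+1}(v)=\pi(s,v)$, because this path has at most $kL$ arcs. This proves (3). The case $i=k$ says that $\mathrm{Sweep}(D)$ is a solver. ∎

### 4.4 Recursion on the vertex set

We define a candidate function $\mathrm{Solve}_d(U)$ for every set $U$ with $|U|\le4k^d$. For $d=0$, use Lemma 7 with $Z=U$. For $d\ge1$, put $q=k^{d-1}$ and $m=4q$, and proceed as follows.

1. Start with $Z=\emptyset$. While some component $B$ of $U-Z$ has more than $4q$ vertices and is not $q$-solid, add to $Z$ a set $S\subseteq B$ witnessing this. Find $S$ by trying all sets of size at most $c$.
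2. For a component $B$ of $U-Z$ and a set $A\subseteq B$ with $|A|\le c$, define $Q_{B,A}$ on $B\setminus A$ as follows. If $u,v$ lie in the same component $D$ of $B-A$, its value is $\mathrm{Sweep}(D)(u,v)$, computed with $Q_C=\mathrm{Solve}_{d-1}(C)$. Otherwise its value is $\bot$.
3. Define $Q$ on $U\setminus Z$ as follows. If $u,v$ lie in the same component $B$, its value is the best of $\mathrm{Hub}(B,A,Q_{B,A})(u,v)$ over all such sets $A$. Otherwise its value is $\bot$.
4. Set $\mathrm{Solve}_d(U)=\mathrm{Hub}(U,Z,Q)$.

The functions in items 2 and 3 are evaluated on demand.

**Lemma 9.** The set $Z$ has at most $4ck$ vertices, and $\mathrm{Solve}_d(U)$ is a solver for $U$.

*Proof.* The case $d=0$ follows from Lemma 7, so let $d\ge1$. Consider the potential
$$\sum_B\max(|B|-q,0),$$
summed over the components of $U-Z$. Initially it is at most $|U|\le4kq$.

An iteration replaces a component $B$ with $|B|>4q$ by components with at most $|B|-q$ vertices each. Whether zero, one, or at least two of them have more than $q$ vertices, their total contribution is at most $|B|-2q$. So the potential drops by at least $q$. There are at most $4k$ iterations, which gives $|Z|\le4ck$.

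For correctness, use induction on $d$. Each final component $B$ has a set $A$ of size at most $c$ such that all components of $B-A$ are $m$-splittable. If $|B|\le4q$, take $A=\emptyset$. Otherwise $B$ is $q$-solid and Lemma 6 applies.

A path in $B-A$ lies in one component $D$, and $|D|\le km$. So for this $A$, Lemma 8 and induction show that $Q_{B,A}$ is a solver. By Lemma 7, $\mathrm{Hub}(B,A,Q_{B,A})$ is a solver for $B$. Other choices of $A$ yield only actual paths of $G$ or $\bot$, so they cannot displace $\pi(u,v)$. Hence $Q$ is a solver for $U\setminus Z$. Lemma 7 completes the proof. ∎

### 4.5 Proof of Theorem 1

**From one router to the next.** Since $4k^\lambda\ge n$, the function $\mathrm{Solve}_\lambda(V(G))$ is a $kL$-router. We first bound its cost with each call to $R$ counted as one step.

Apart from recursive calls and membership tests for $U$, an invocation of $\mathrm{Solve}_d(U)$ consists of a constant number of nested routines. By Lemmas 7–9, it takes $N^{O(1)}$ steps and $O(k^2\log N)$ space. The constants depend only on $h$.

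A recursive call on $C$ needs a membership test for $C$. The caller's stored data specify $Z$, $B$, $A$, $D$ and $C$, and these data do not change during the call. By Lemma 8 and [Rei], the test is a logspace procedure that reads these data and queries only $R$ and membership in $U$. In particular, **it never calls Solve**. A membership test at any depth thus unfolds into $O(\lambda)$ nested logspace procedures. It costs $N^{O(\lambda)}$ steps and $O(\lambda\log N)$ space.

The recursion of Solve has depth $\lambda$ and polynomial branching. Including membership tests, the new router therefore takes $N^{O(\lambda)}$ steps and $O(\lambda k^2\log N)$ space.

**Iterating.** Let $R_0(u,v)$ be the one-vertex path if $u=v$, the arc $(u,v)$ if it exists, and $\bot$ otherwise. This is a $1$-router. Applying the construction repeatedly gives a $k^j$-router $R_j$ for each $j\le\lambda$.

Since $k^\lambda\ge n$, the router $R_\lambda$ returns $\pi(u,v)$ for every reachable pair, and necessarily $\bot$ for every other pair. Over the $\lambda$ constructions, times multiply and spaces add. The totals are $N^{O(\lambda^2)}$ time and $O(\lambda^2k^2\log N)$ space. The original weight of the output path is obtained by a logspace summation.

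**Negative cycles.** For arbitrary weights, the same program obeys the same resource bounds and still returns actual paths or $\bot$. Let $\rho_u(v)=w(R_\lambda(u,v))$, with $w(\bot)=\infty$. For every $u$, check that $\rho_u(u)=0$ and that
$$\rho_u(y)\le\rho_u(x)+w(x,y)$$
for every arc $(x,y)$ with $\rho_u(x)<\infty$.

If there is no negative cycle, these values are the true distances and all checks pass. Conversely, suppose all checks pass, and let $u$ lie on a cycle. Then $\rho_u$ is finite around the cycle, and summing the inequalities shows that the cycle has nonnegative weight. ∎

## 5. Sequence problems

The *alignment grid* has vertices $(i,j)$ for $0\le i\le n_1$ and $0\le j\le n_2$, where $1\le n_1,n_2\le n$. Arcs go from $(i,j)$ to $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$. This graph is planar and acyclic.

### Proof of Corollary 2

Each problem is a corner-to-corner shortest-path problem on such a grid.

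- **Edit distance.** Arcs carry the deletion, insertion and substitution costs.
- **LCS.** Diagonal arcs at matching symbols have weight $-1$. All other arcs have weight $0$.
- **LIS of $x_1,\dots,x_n$.** The diagonal arc entering $(i,j)$ has weight $-1$ when $j=1+|\{i':x_{i'}<x_i\}|$. All other arcs have weight $0$.
- **Dynamic time warping.** Vertices are pairs of positions, and an arc carries the cost of its head. The cost of the initial pair is added at the end.

The grid has $O(n^2)$ vertices and is logspace-computable. The alignment or subsequence is logspace-computable from a shortest path. Compose these maps with Theorem 1, using $\varepsilon/2$ in place of $\varepsilon$. ∎

### Proof of Theorem 3

We allow any $O(\log n)$-bit integer arc weights computable in constant time. Space is counted here in $O(\log n)$-bit words.

Put $b=\lceil n/k\rceil$, so that $k\le k^3\le b$. Level $0$ is the single vertex $(0,0)$. For $1\le j\le\lceil n_1/b\rceil\le k$, level $j$ is row $\min(jb,n_1)$. We name the vertices of a level by their columns.

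Let $d_j(v)$ be the distance from $(0,0)$ to vertex $v$ of level $j$. Let $\delta_j(u,v)$ be the distance from $u$ in level $j-1$ to $v$ in level $j$. Then
$$d_j(v)=\min_u\bigl(d_{j-1}(u)+\delta_j(u,v)\bigr).\tag{4}$$
Let $p_j(v)\le v$ be the least minimizer.

The function $p_j$ is nondecreasing, by the standard crossing argument. Suppose $v<v'$ and $p_j(v)>p_j(v')$. By planarity, shortest paths from $p_j(v)$ to $v$ and from $p_j(v')$ to $v'$ share a vertex. Exchanging their tails preserves the total weight. So $p_j(v')$ is also a minimizer for $v$, a contradiction.

**Strip sweep.** Let $I$ and $I'$ be intervals of levels $j-1$ and $j$, with $\min I\le\min I'$. Suppose labels on $I$ are supplied from left to right. Column-by-column dynamic programming on pairs (value, starting column) evaluates (4) with these labels and with $u$ restricted to $I$. It yields the value and least minimizer for each $v\in I'$, from left to right. It takes $O(b)$ words and $O(b(\max I'-\min I+1))$ time.

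**Summaries.** The *trace* of $v$ in level $i$ is $(v_0,\dots,v_i)$, where $v_i=v$ and $v_{j-1}=p_j(v_j)$. Each coordinate is nondecreasing in $v$. Group the vertices of level $i$ by the value of
$$\Bigl\lfloor \frac{v_0+\dots+v_i}{b}\Bigr\rfloor .$$
The groups are intervals, and there are at most $k^2+1$ of them. The *summary* of the level stores the traces of the first and last vertex of each group. It takes $O(k^3)=O(b)$ words.

**Recovering a level from its summary.** Fix a group. Let $I_j$ be the interval between the $j$th coordinates of its two stored traces. The trace of every vertex in the group lies in $I_0\times\dots\times I_i$. By the grouping rule, $\sum_j|I_j|\le b+k$.

Run strip sweeps through $I_0,\dots,I_i$, storing all labels and least minimizers in $O(b)$ words. No computed label is smaller than the true distance. By induction along the trace of any vertex in the group, the labels and least minimizers on that trace are exact. The time is
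$$O\Bigl(b\sum_{j=1}^{i}\bigl(|I_j|+\min I_j-\min I_{j-1}\bigr)\Bigr)=O(bn).$$
Processing the groups in order enumerates all distances and traces of level $i$, from left to right. This takes $O(k^2bn+nk)=O(n^2k)$ time and $O(b)$ words.

**Advancing one level.** Feed this enumeration to a strip sweep over all columns. It produces $d_{i+1}(v)$ and $p_{i+1}(v)$ for increasing $v$. Since $p_{i+1}$ is nondecreasing, a second copy of the enumeration supplies the traces of the vertices $p_{i+1}(v)$ in a single pass. We thus obtain the traces of level $i+1$ in order. From them we build its summary, and then discard the old one.

There are at most $k$ advances, so the total is $O(n^2k^2)$ time and $O(b)$ words. The last advance gives the distance and trace of $(n_1,n_2)$. Between consecutive vertices of this trace, Hirschberg's algorithm [Hir] outputs a shortest path. Each of these rectangles has height at most $b$, so this takes $O(b+\log n)=O(b)$ words and $O(n^2)$ time in total. ∎
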